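# Well-posedness of the Chern–Simons–Dirac system in the charge class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Simons–Dirac system on $\mathbb R^{1+2}$ is locally well-posed for arbitrary spinor data in the scaling-critical space $L^2$, and globally well-posed when the charge is small. Both statements hold for every mass $m\ge0$, in the Lorenz gauge and in the Coulomb gauge.

## 1. Introduction

### 1.1 The system

After a constant unitary change of spinor basis, the Dirac matrices are

$$\alpha^0=I,\quad \alpha^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \alpha^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \beta=\begin{pmatrix}0&-i\\i&0\end{pmatrix}.$$

For a real 1-form $A$ put $\alpha(A)=A_\mu\alpha^\mu$. For spinors $u,v$ put $J^\mu=\operatorname{Re}\langle u,\alpha^\mu v\rangle$ and

$$j(u,v)=J^0\,dx^1\wedge dx^2+J^1\,dx^2\wedge dt+J^2\,dt\wedge dx^1,\qquad j(u)=j(u,u).$$

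With the coupling constant absorbed into $\psi$, the Chern–Simons–Dirac system is

$$dA=-j(\psi),\qquad \alpha^\mu\partial_\mu\psi=i\big(\alpha(A)-m\beta\big)\psi. \tag{CSD}$$

It is invariant under $(A,\psi)\mapsto(A+d\chi,e^{i\chi}\psi)$. The charge $\|\psi(t)\|_2^2$ is conserved and scale invariant.

The Lorenz gauge is $\partial_tA_0=\partial_1A_1+\partial_2A_2$. The Coulomb gauge is $A=-Kj(\psi)$, where

$$(KF)_\nu(t,x)=\sum_{k=1}^2\partial_k\Delta^{-1}F_{k\nu}=\frac1{2\pi}\int\frac{(x-y)^k}{|x-y|^2}F_{k\nu}(t,y)\,dy .$$

We write $a^C[\psi]$ for the spatial part of $-Kj(\psi)$. It depends only on $|\psi|^2$.

### 1.2 Previous results

* **Lorenz gauge.** Huh and Oh [HO], and independently Okamoto [O], proved local well-posedness in $H^s$ for $s>1/4$. Cho and Hong [CH] reached $B^{1/4}_{2,1}$. For $s<1/4$ the flow map of the reduced wave–Dirac system is not $C^2$ in $H^s$ [O, CH]. Pecher [P] treated Fourier–Lebesgue spaces; on the Sobolev scale his range is again $s>1/4$.
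* **Coulomb gauge.** The range $s>1/4$ is due to Okamoto [O] and to Bournaveas, Candy and Machihara [BCM]. A preprint of Hong and Lee [HL] states local well-posedness for $s>0$.
* **Global solutions.** Chae and Oh [CO] treated small, smooth, localized data with $m>0$. Lee and Yang [LY] list global existence for the Coulomb-gauge equation as an open problem.

To my knowledge, no earlier result reaches $L^2$ in any gauge, or gives global existence from smallness of the charge alone.

### 1.3 New results

Let $U(y,r)$ be the open disc with centre $y$ and radius $r$. Let $\varepsilon>0$ be the absolute constant fixed in Section 5. We consider data sets $\mathcal D\subset L^2(\mathbb R^2;\mathbb C^2)$ and time intervals $I$ of two kinds.

* **(L)** $\mathcal D=\{\psi_0:\|\psi_0\|_2<M,\ \sup_y\|\psi_0\|_{L^2(U(y,10r))}<\varepsilon\}$ and $I=[-r,r]$, where $M,r>0$ and $mr\le1$.
* **(G)** $\mathcal D=\{\psi_0:\|\psi_0\|_2<\varepsilon\}$ and $I=[-\tau,\tau]$, with $\tau>0$ arbitrary.

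These sets are open and translation invariant. Every $\psi_0\in L^2$ lies in a set of type (L).

**Theorem 1 (Coulomb gauge).** *Each $\psi_0\in C_c^\infty\cap\mathcal D$ has a unique smooth solution on $I$. The solution map extends uniquely to a Lipschitz map $\mathcal D\to C(I;L^2)$. Its Lipschitz constant depends only on $M$ in case (L), and is at most $C^{1+m\tau}$ in case (G). For $0<s<1$ it restricts to a continuous map $\mathcal D\cap H^s\to C(I;H^s)$.*

In the Lorenz gauge, the constraint $\partial_1A_2-\partial_2A_1=-|\psi|^2$ means that the data have the form

$$\psi(0)=\psi_0,\qquad A_0(0)=a_0,\qquad (A_1,A_2)(0)=a^C[\psi_0]+b,\qquad \operatorname{curl}b=0 .$$

The $1/|x|$ tail of $a^C[\psi_0]$ must be allowed. Indeed, the Fourier transform of the constraint near $\xi=0$ shows that $(A_1,A_2)(0)\in L^2$ forces $\psi_0=0$.

**Theorem 2 (Lorenz gauge).** *Let $0\le s<1$. Data with $\psi_0\in C_c^\infty\cap\mathcal D$ and $a_0,b\in H^\infty$ have a unique smooth solution on $I$. The solution map extends uniquely to a continuous map*

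$$(\mathcal D\cap H^s)\times L^2\times\{b\in L^2:\operatorname{curl}b=0\}\ni(\psi_0,a_0,b)\longmapsto(\psi,A)\in C(I;H^s)\times C(I;H^{-2}_{\rm loc}).$$

**Proposition 3.** *These solutions conserve charge, and satisfy $dA=-j(\psi)$ and the gauge condition in distributions. Near each interior point of $I\times\mathbb R^2$ there is a real $\chi\in L^1$ such that $B=A-d\chi$ and $\phi=e^{-i\chi}\psi$ satisfy $B\in L^1$ and $\alpha(B)\phi\in L^1$, and solve (CSD) in distributions.*

The exponent $s=0$ is optimal. For $s<0$ we have $e^{inx^1}\psi_0\to0$ in $H^s$, while the magnetic field $-|\psi_0|^2$ does not change.

In the Lorenz gauge we claim only continuous dependence, with $A$ in a weak topology, so there is no conflict with [O, CH]. Rough solutions are unique as limits of smooth ones; unconditional uniqueness is not claimed. We do not treat the Higgs system also studied in [HO].

### 1.4 Method

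We measure a potential by its total variation along causal curves, modulo gauge. This quantity controls the linear Dirac flow in $L^2$ (Section 2). The current of a free $L^2$ wave has a potential of finite variation (Section 3). A gluing argument along a foliation adapted to the potential transfers this fact to interacting waves (Section 4).

The use of plane waves together with fluxes through null surfaces goes back to Tataru [T]; for cubic Dirac equations see [BC, BH]. Section 3 uses an explicit form of Lions–Peetre bilinear interpolation. Section 4 uses the Tomonaga–Schwinger interaction picture.

## 2. Fluxes and causal norms

### 2.1 Fluxes

A field is *regular* if it is smooth and compactly supported in $x$, locally uniformly in $t$. A *free wave* is a regular solution of $\alpha^\mu\partial_\mu u=0$ on $\mathbb R^3$.

A *slice* is a graph $S=\{t=h(x)\}$ with $h$ bounded and 1-Lipschitz. The pullback of $j(u,v)$ to $S$ is

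$$\operatorname{Re}\langle u,(I-\alpha^k\partial_kh)v\rangle\,dx,$$

and the matrix here is nonnegative. For a 2-form $F$ and a Borel spinor field $u$, define

$$\|F\|_{\rm fl}=\sup_S\int_S\big|F|_S\big|,\qquad E(u)^2=\sup_S\int_Sj(u).$$

Fields on a slab are extended by zero. Truncating $h$ shows that only slices inside the slab then matter. The norm $E$ dominates $\sup_t\|u(t)\|_2$, and

$$E(gu)\le\sup|g|\,E(u),\qquad \|j(u,v)\|_{\rm fl}\le E(u)E(v)\tag{2.1}$$

for scalar functions $g$.

If $u$ is regular and $\alpha^\mu\partial_\mu u=iVu$ with $V$ Hermitian, then $j(u)$ is closed. Its flux through every slice therefore equals $\|u(0)\|_2^2$.

Write $\omega_\theta=(\cos\theta,\sin\theta)$.

**Lemma 2.1.** *Let $F$ be a closed regular 2-form. Then $dKF=F$. If $\gamma(\rho)=(h(\rho),x_0+\rho n)$ for $\rho$ in a compact interval, with $|n|=1$ and $|h'|\le1$, then*

$$\Big|\int_\gamma KF\Big|\le3\|F\|_{\rm fl}.$$

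*Proof.* With $\omega=\omega_\theta$ regarded as a spatial vector, set

$$(K_\theta F)(X)=-\int_0^\infty F_{(t,x+\rho\omega)}(\omega,X)\,d\rho .$$

Cartan's formula gives $dK_\theta F=F$. Polar coordinates show that $KF$ is the mean of $K_\theta F$ over $\theta$. Differentiating in $\theta$, integrating by parts in $\rho$, and using $dF=0$, we get

$$\partial_\theta(K_\theta F)(X)=\int_0^\infty\big[\partial_\omega F(\omega^\perp,X)-\partial_{\omega^\perp}F(\omega,X)\big]\rho\,d\rho=-\partial_X\int_0^\infty F_{12}(t,x+\rho\omega)\,\rho\,d\rho .$$

Hence, for each $\theta$, we have $KF=K_\theta F+d\vartheta$ with $|\vartheta|\le\|F_{12}(t)\|_1\le\|F\|_{\rm fl}$.

Choose $\omega\perp n$. Up to sign, $\int_\gamma K_\theta F$ is the integral of $F$ over $\gamma+[0,\infty)\omega$. This surface is part of the slice $t=h(n\cdot(x-x_0))$, with $h$ extended by constants. So this integral is at most $\|F\|_{\rm fl}$ in absolute value. ∎

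### 2.2 Causal norms

A vector $X$ is *causal* if $X^0\ge|(X^1,X^2)|$. A *causal path* is a polygonal path with causal tangent vectors. For a smooth real 1-form $B$ and a closed set $\Omega\subset\mathbb R^3$, put

$$\|B\|_\Omega=\sup_{\gamma\ \rm causal}\int1_\Omega(\gamma)\,|B(\dot\gamma)|\,d\rho .$$

If $\Omega$ is compact, then $\|B\|_\Omega\le C_\Omega\sup_\Omega|B|$. For compact $\Omega$, and for smooth closed 2-forms $F$ on $\mathbb R^3$, define

$$\|A\|_{\mathcal G(\Omega)}=\inf_\chi\Big(\|A-d\chi\|_\Omega+\sup_\Omega|\chi|\Big),$$

$$[F]=\sup_{\Omega\ \rm compact}\ \inf_{dB=F}\|B\|_\Omega,\qquad \|F\|_*=[F]+\|F\|_{\rm fl}.$$

Here $\chi$ and $B$ are real and smooth on $\mathbb R^3$. All these quantities are subadditive.

If smooth closed forms $F_n$ converge locally uniformly to a smooth form $F$, then

$$[F]\le\liminf_n\,[F_n].\tag{2.2}$$

Indeed, the formula in the Poincaré lemma gives primitives of $F-F_n$ that tend to zero locally uniformly.

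**Lemma 2.2.** *If $F$ is closed and regular on $\mathbb R^3$, then $\|KF\|_{\mathcal G(\Omega)}\le6\|F\|_*$ for every compact $\Omega$.*

*Proof.* Each point of $\Omega$ can be joined to the origin by two null segments, lying in a fixed compact set $\Omega'\supset\Omega$. If $dB=F$, then $KF-B=d\chi$ with $\chi(0)=0$. Integrating along the two segments and using Lemma 2.1 gives

$$\sup_\Omega|\chi|\le6\|F\|_{\rm fl}+2\|B\|_{\Omega'}.$$

Add $\|B\|_\Omega$ and take the infimum over $B$. ∎

**Lemma 2.3.** *Let $B$ be a smooth compactly supported real 1-form, and let $\delta>0$. There is a smooth function $T_B:\mathbb R^3\to[0,\|B\|_{\mathbb R^3}+\delta]$ such that $|B(X)|\le dT_B(X)$ for all causal $X$. In particular, $\pm\alpha(B)\le\alpha(dT_B)$.*

*Proof.* Let $T_0(p)$ be the supremum of $\int|B(\dot\gamma)|$ over causal paths ending at $p$. It is lower semicontinuous, takes values in $[0,\|B\|_{\mathbb R^3}]$, and satisfies

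$$T_0(p+X)-T_0(p)\ge\int_0^1|B_{p+\rho X}(X)|\,d\rho$$

for causal $X$. Convolve $T_0$ and $B$ with the same nonnegative mollifier. The results satisfy $d\widetilde T_0(X)\ge|\widetilde B(X)|$.

The error $B-\widetilde B$ is supported in a fixed compact set and can be made uniformly small. Adding a small multiple of $\pi/2+\arctan t$ to $\widetilde T_0$ therefore gives $T_B$.

The last assertion holds because $(\langle u,\alpha^\mu u\rangle)_\mu$ is causal for every $u\in\mathbb C^2$. ∎

A *clock* is a smooth function $T=ct+T_1$, where $c>0$, $T_1$ is bounded, and $dT_1(X)\ge0$ for causal $X$. Then $\partial_tT\ge c+|\nabla_xT|$. Thus $(T,x)$ are global coordinates, the level sets $S_\lambda=\{T=\lambda\}$ are slices, and $N=\alpha(dT)\ge cI$. Moreover,

$$\int_{S_\lambda}j(u)=\int_{S_\lambda}\langle u,Nu\rangle\frac{dx}{\partial_tT}.\tag{2.3}$$

**Lemma 2.4.** *For $B$ as in Lemma 2.3,*

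$$\int_{\mathbb R^3}|\langle u,\alpha(B)v\rangle|\le\|B\|_{\mathbb R^3}E(u)E(v).$$

*Proof.* Use the clock $T=\delta t+T_B$. Since $\pm\alpha(B)\le N$, the integrand is at most $\langle u,Nu\rangle^{1/2}\langle v,Nv\rangle^{1/2}$. On the support of $B$, the values of $T$ lie in an interval of length $\|B\|_{\mathbb R^3}+O(\delta)$. Change variables to $(T,x)$, apply Cauchy–Schwarz and (2.3), and let $\delta\to0$. ∎

## 3. The current of a free wave

**Proposition 3.1.** *Free waves $u,v$ satisfy $\|j(u,v)\|_*\lesssim\|u(0)\|_2\|v(0)\|_2$.*

*Proof.* By (2.1), it suffices to estimate $[j(u,v)]$. The matrices $\alpha^\mu$ are real, so we may assume that $u,v$ are real. By (2.2) and approximation in $H^2$, we may replace them by real solutions whose data have Fourier transforms in $C_c^\infty(\mathbb R^2\setminus\{0\})$.

**Step 1: plane waves.** For $0\le\theta<2\pi$ set

$$e_\theta=\big(\cos\tfrac\theta2,\ \sin\tfrac\theta2\big),\qquad \sigma_\theta(t,x)=t-x\cdot\omega_\theta .$$

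Then $(\alpha\cdot\omega_\theta)e_\theta=e_\theta$. A *profile* is a real measurable function $f(\theta,\sigma)$ that is smooth in $\sigma$, with $\partial_\sigma^lf$ bounded for every $l\ge0$. Write $f'=\partial_\sigma f$ and

$$u_f(p)=\int_0^{2\pi}e_\theta\,f'(\theta,\sigma_\theta(p))\,d\theta .$$

Fourier inversion in polar coordinates gives $u=u_f$, where

$$f(\theta,\sigma)=\frac i{(2\pi)^2}\int_{\mathbb R}e^{-i\rho\sigma}\operatorname{sgn}(\rho)\;e_\theta\cdot\widehat{u(0)}(\rho\omega_\theta)\,d\rho .$$

By Plancherel, $\||\partial_\sigma|^{1/2}f\|_{L^2(d\theta\,d\sigma)}=c\|u(0)\|_2$. Similarly, $v=u_g$.

**Step 2: a potential.** We claim that all profiles satisfy

$$[j(u_f,u_g)]\lesssim\min\big(\|f\|_4\|g'\|_{4/3},\ \|f'\|_{4/3}\|g\|_4\big),\tag{3.1}$$

with norms taken in $(\theta,\sigma)$. Since $j$ is symmetric, it suffices to prove the first bound.

The components $J^\mu$ of $j(e_\theta,e_\varphi)$ are $\cos\frac{\varphi-\theta}2$, $\cos\frac{\varphi+\theta}2$ and $\sin\frac{\varphi+\theta}2$. Comparing coefficients gives

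$$d\sigma_\theta\wedge d\sigma_\varphi=2\sin\tfrac{\varphi-\theta}2\;j(e_\theta,e_\varphi).\tag{3.2}$$

Define

$$\mathcal Hk(\varphi)=\mathrm{p.v.}\int_0^{2\pi}\frac{k(\theta)\,d\theta}{2\sin\frac{\varphi-\theta}2}.$$

Since $e^{ia}/\sin a=\cot a+i$, this operator is, up to unimodular factors, a linear combination of the conjugate function and the mean. It is therefore bounded on $L^q(w)$ for every Muckenhoupt weight $w\in A_q$ on the circle, $1<q<\infty$ [HMW].

A power weight $|\theta|^a$ belongs to $A_4$ exactly when $-1<a<3$. Hence

$$\int|\mathcal Hk|^4w\,d\theta\le C\int|k|^4w\,d\theta\tag{3.3}$$

for $w=1-\cos(\theta-\theta_0)$, uniformly in $\theta_0$. For causal $X$, the function $\theta\mapsto d\sigma_\theta(X)$ is a nonnegative combination of two such weights. So (3.3) holds for it with the same constant.

Put $f^p(\theta)=f(\theta,\sigma_\theta(p))$. The map $p\mapsto f^p$ is smooth into $L^2(0,2\pi)$. Thus

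$$B_p=\int_0^{2\pi}(\mathcal Hf^p)(\varphi)\,(g')^p(\varphi)\,d\sigma_\varphi\;d\varphi$$

is a smooth 1-form. Each form $(g')^p(\varphi)\,d\sigma_\varphi$ is exact, so (3.2) gives

$$dB=\mathrm{p.v.}\iint(f')^p(\theta)\,(g')^p(\varphi)\,\frac{d\sigma_\theta\wedge d\sigma_\varphi}{2\sin\frac{\varphi-\theta}2}\,d\theta\,d\varphi=j(u_f,u_g).$$

Let $\gamma$ be a causal path, and put $w(\theta,\rho)=\frac d{d\rho}\sigma_\theta(\gamma(\rho))\ge0$. Hölder's inequality and (3.3) give

$$\int|B(\dot\gamma)|\,d\rho\lesssim\Big(\iint|f^{\gamma(\rho)}|^4w\,d\theta\,d\rho\Big)^{1/4}\Big(\iint|(g')^{\gamma(\rho)}|^{4/3}w\,d\theta\,d\rho\Big)^{3/4}.$$

For each $\theta$, make the monotone substitution $\sigma=\sigma_\theta(\gamma(\rho))$. The right side is then at most $\|f\|_4\|g'\|_{4/3}$. This proves (3.1).

**Step 3: interpolation.** Return to the profiles of Step 1. Let $P_k$, $k\in\mathbb Z$, be Littlewood–Paley projections in $\sigma$, and let $\widetilde P_k$ be wider ones with $\widetilde P_kP_k=P_k$. Take all symbols real and even. Normalize so that $\sum_k2^k\|P_kf\|_2^2=1$, and likewise for $g$.

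For $n\in\mathbb Z$ define

$$Z_{k,n}=\{(\theta,\sigma):4^n\le2^{-k/2}|P_kf|<4^{n+1}\},\qquad f_n=\sum_k\widetilde P_k(1_{Z_{k,n}}P_kf),$$

$$\mu_n=\sum_k2^k\|1_{Z_{k,n}}P_kf\|_2^2\approx16^n\sum_k4^k|Z_{k,n}| .$$

Then $\sum_n\mu_n=1$. Only finitely many $k$ occur, so $f_n=0$ for large $n$, and $\|\partial_\sigma^lf_n\|_\infty\le C_{f,l}4^n$. Thus the $f_n$ are profiles, and $\sum_nf_n=f$ uniformly with all $\sigma$-derivatives.

For $1<q<\infty$ we have the Littlewood–Paley inequality

$$\Big\|\sum_k\widetilde P_kh_k\Big\|_q\lesssim\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_q,$$

and the same inequality with $2^{-k}\partial_\sigma\widetilde P_k$ in place of $\widetilde P_k$. A sum of distinct powers of 2 is at most twice its largest term, so

$$\|f_n\|_4^4\lesssim\iint\Big(\sum_k2^k16^n1_{Z_{k,n}}\Big)^2\lesssim16^{2n}\sum_k4^k|Z_{k,n}|\lesssim16^n\mu_n .$$

Similarly,

$$\|f_n'\|_{4/3}^{4/3}\lesssim\iint\Big(\sum_k2^{3k}16^n1_{Z_{k,n}}\Big)^{2/3}\le16^{2n/3}\sum_k4^k|Z_{k,n}|\lesssim16^{-n/3}\mu_n .$$

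That is,

$$\|f_n\|_4\lesssim2^n\mu_n^{1/4},\qquad\|f_n'\|_{4/3}\lesssim2^{-n}\mu_n^{3/4}.$$

Decompose $g=\sum_lg_l$ in the same way, with weights $\nu_l$. Use the first bound in (3.1) when $n\le l$, and the second otherwise. This gives

$$[j(u_{f_n},u_{g_l})]\lesssim2^{-|n-l|}(\mu_n+\nu_l).$$

Summing over $n,l$ and using (2.2), we obtain $[j(u,v)]\lesssim1$. ∎

## 4. The current of a wave with a potential

A dot denotes $\partial_\lambda$.

**Lemma 4.1 (gluing).** *Let $T$ be a clock. Let $F_\lambda$, $\lambda\in\mathbb R$, be a jointly smooth family of closed 2-forms that are regular locally uniformly in $\lambda$. Suppose that $\dot F_\lambda=0$ outside $[\lambda_0,\lambda_0+\ell]$, where $\ell\ge1$, and that*

$$\|F_{\lambda_0}\|_*\le\Gamma,\qquad\sup_\lambda\|\dot F_\lambda\|_*\le\Gamma .$$

*If the form $F(p)=F_{T(p)}(p)$ is closed, then $[F]\lesssim\ell\,\Gamma$.*

*Proof.* We may assume $\Gamma>0$. Fix a compact set $\Omega$. Let $\Omega'$ be a compact set containing $\Omega$ and the points $S_\lambda\cap\{x=0\}$ for $\lambda\in T(\Omega)$.

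By Lemma 2.2, for each $\lambda$ there is $\chi_\lambda$ such that $c_\lambda=K\dot F_\lambda-d\chi_\lambda$ satisfies

$$\|c_\lambda\|_{\Omega'}+\sup_{\Omega'}|\chi_\lambda|<7\Gamma .\tag{4.1}$$

A function that works for one $\lambda$ also works for nearby values, and the condition is convex in $\chi_\lambda$. A partition of unity in $\lambda$ therefore makes $\chi_\lambda$ jointly smooth, and zero for $\lambda$ outside $W=[\lambda_0-1,\lambda_0+\ell+1]$.

Choose $B^0$ with $dB^0=F_{\lambda_0}$ and $\|B^0\|_\Omega\le2\Gamma$. Set

$$B(p)=B^0(p)+\int_{-\infty}^{T(p)}c_\lambda(p)\,d\lambda,\qquad c(p)=c_{T(p)}(p).$$

Then $\|B\|_\Omega\lesssim\ell\,\Gamma$ and $dB=F+dT\wedge c$.

Since $F$ is closed, so is $dT\wedge c$. In the coordinates $(T,x)$, this says that the pullback of $c_\lambda$ to $S_\lambda$ is closed for every $\lambda$.

For $p=(t,x)\in S_\lambda$, let $g(p)$ be the integral of $c_\lambda$ along the curve in $S_\lambda$ above the segment $[0,x]$. The function $g$ is smooth, and $dT\wedge dg=dT\wedge c$. Hence

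$$d(B+g\,dT)=F .$$

Lemma 2.1 and (4.1) give $|g|\le17\Gamma$ on $\Omega$. Also $g=0$ unless $T\in W$, and $T$ is monotone along causal paths. Therefore $\|g\,dT\|_\Omega\le17\Gamma(\ell+2)$. All bounds are independent of $\Omega$. ∎

In the rest of the paper, primes label a second solution.

**Proposition 4.2.** *Let $0\le m\le1$ and $\Omega=[-1,1]\times\overline U$, where $U$ is an open disc. Let $\phi,\phi'$ be regular solutions of the Dirac equation in (CSD) on $[-1,1]\times\mathbb R^2$, with smooth real potentials $B,B'$ and with spatial supports in $U$. Put*

$$Q=\|\phi(0)\|_2+\|\phi'(0)\|_2,\qquad D=\|\phi(0)-\phi'(0)\|_2+\|B-B'\|_\Omega\|\phi'(0)\|_2 .$$

*Then $E(\phi-\phi')\le2D$, and, with an absolute constant,*

$$\|Kj(\phi)-Kj(\phi')\|_{\mathcal G(\Omega)}\lesssim(1+\|B\|_\Omega+\|B'\|_\Omega)\,QD .$$

*Proof.* **Extension to $\mathbb R^3$.** Extend $B,B'$ smoothly and multiply them by $\eta(t)\zeta(x)$. Here $0\le\eta,\zeta\le1$, the function $\zeta\in C_c^\infty(U)$ equals 1 on the supports of the spinors, and $\eta\in C_c^\infty(-2,2)$ equals 1 on $[-1,1]$.

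If $\eta$ is supported close enough to $[-1,1]$, the norms on $\mathbb R^3$ of the new forms $B$, $B'$, $B-B'$ exceed the old norms on $\Omega$ by arbitrarily little. So it suffices to prove the estimates with norms on $\mathbb R^3$. We may also replace $\|B-B'\|$ in $D$ by an arbitrary number $\kappa>\|B-B'\|_{\mathbb R^3}$.

Extend $\phi$ to a regular solution on $\mathbb R^3$ of

$$\alpha^\mu\partial_\mu\phi=iV\phi,\qquad V=\alpha(B)-m\eta\beta,$$

and extend $\phi'$ in the same way, with $V'$. Since $K$ acts at fixed time, this changes nothing on $\Omega$.

**Energy estimate.** The difference $w=\phi-\phi'$ satisfies

$$\partial_\mu\langle w,\alpha^\mu w\rangle=2\operatorname{Re}\langle w,i\alpha(B-B')\phi'\rangle .$$

Integrate between $\{t=0\}$ and a slice, and use Lemma 2.4. This gives

$$E(w)^2\le\|w(0)\|_2^2+2\kappa E(w)\|\phi'(0)\|_2 .$$

Since $E(w)\le Q<\infty$, we conclude that $E(w)\le2D$.

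**Comparison with free waves.** By Lemma 2.3 we can choose the clock

$$T=t+T_B+T_{B'}+\kappa^{-1}T_{B-B'}$$

with $0\le T-t\le L:=2+\|B\|_{\mathbb R^3}+\|B'\|_{\mathbb R^3}$. The matrix $N=\alpha(dT)$ satisfies

$$N\ge I,\qquad\pm V\le N,\qquad\pm V'\le N,\qquad\pm(V-V')\le\kappa N .\tag{4.2}$$

In the coordinates $(T,x)$, the free equation is $N\partial_Tu+\alpha^k\partial_ku=0$. This is a symmetric hyperbolic system with smooth coefficients and propagation speed at most 1. Hence there is a unique free wave $u_\lambda$ equal to $\phi$ on $S_\lambda$. It is jointly smooth and is regular locally uniformly in $\lambda$. Define $u'_\lambda$ from $\phi'$ in the same way.

Apply $\alpha^\mu\partial_\mu$ to the identity $\phi(p)=u_{T(p)}(p)$, and to its analogue for $\phi'$. We obtain

$$\dot u_\lambda=iN^{-1}V\phi,\qquad\dot u'_\lambda=iN^{-1}V'\phi'\qquad\text{on }S_\lambda .$$

In particular, $\dot u_\lambda=\dot u'_\lambda=0$ for $\lambda\notin[-2,2+L]$.

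The $E$-norm of a free wave can be computed on $S_\lambda$ by (2.3). By (4.2), the matrices $N^{-1}V$, $N^{-1}V'$ and $N^{-1}(V-V')$ have norms at most $1$, $1$ and $\kappa$ for the inner product $\langle\cdot,N\cdot\rangle$. Thus

$$E(u_\lambda+u'_\lambda)\le Q,\qquad E(\dot u_\lambda+\dot u'_\lambda)\le Q,$$

$$E(u_\lambda-u'_\lambda)\le2D,\qquad E(\dot u_\lambda-\dot u'_\lambda)\le3D .$$

Put $F_\lambda=j(u_\lambda-u'_\lambda,\,u_\lambda+u'_\lambda)$. Proposition 3.1 gives

$$\|F_\lambda\|_*+\|\dot F_\lambda\|_*\lesssim QD .$$

The glued form is $F=j(\phi)-j(\phi')$, which is closed. Lemma 4.1 gives $[F]\lesssim LQD$, and (2.1) gives $\|F\|_{\rm fl}\le2QD$. Lemma 2.2 completes the proof. ∎

## 5. The Coulomb gauge

### 5.1 Smooth solutions

At fixed time, $\|KF\|_\infty\lesssim\|F\|_1+\|F\|_3$ and $\|\nabla KF\|_4\lesssim\|F\|_4$. By Sobolev embedding, the cubic map $\mathcal N(\psi)=\alpha(Kj(\psi))\psi$ is therefore Lipschitz on bounded subsets of $H^k$ for $k\ge1$. The Leibniz rule also gives

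$$\|\mathcal N(\psi)\|_{H^k}\lesssim\|\psi\|_{H^{k-1}}^2\|\psi\|_{H^k},\qquad k\ge2 .$$

So $C_c^\infty$ data have a unique smooth local solution of the Dirac equation with $A=-Kj(\psi)$. It continues as long as its $H^1$ norm stays bounded.

This solution is regular, by finite propagation speed for the linear Dirac equation. Its current is closed, so it solves (CSD) by Lemma 2.1.

The scaling $(A_\mu,\psi)\mapsto\tau(A_\mu,\psi)(\tau\,\cdot)$ replaces $m$ by $m\tau$. It preserves the charge, $E$, and the causal norms.

### 5.2 Small charge

**Proposition 5.1.** *There is an absolute $\varepsilon>0$ with the following property. Let $(A,\psi)$ and $(A',\psi')$ be Coulomb solutions on $[-\tau,\tau]$, where $m\tau\le1$, with $C_c^\infty$ data of $L^2$ norm less than $\varepsilon$. Then, for every compact $\Omega$ in the slab,*

$$E(\psi-\psi')+\|A-A'\|_{\mathcal G(\Omega)}\le C\|\psi_0-\psi_0'\|_2 .$$

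*Proof.* Rescale to $\tau=1$. Enlarge $\Omega$ to a cylinder as in Proposition 4.2. The number $a=\|A\|_{\mathcal G(\Omega)}$ is finite because $A$ is smooth.

Apply Proposition 4.2 with $\phi=e^{-i\chi}\psi$, $\phi'=0$ and $B=B'=A-d\chi$. Since $j(\phi)=j(\psi)$, taking the infimum over $\chi$ gives

$$a\le C(1+2a)\varepsilon^2 .$$

For small $\varepsilon$ this implies $a\le1/2$. The same holds for $A'$, so $a_1=\|A-A'\|_{\mathcal G(\Omega)}\le1$.

Let $0<\delta<1$. Choose $\chi,\zeta$ with

$$\|A-d\chi\|_\Omega\le1,\qquad\|A'-A-d\zeta\|_\Omega+\sup_\Omega|\zeta|\le a_1+\delta .$$

Apply Proposition 4.2 to $\phi=e^{-i\chi}\psi$ and $\phi'=e^{-i\chi-i\zeta}\psi'$, whose potentials are $A-d\chi$ and $A'-d\chi-d\zeta$. We obtain

$$D\le\|\psi_0-\psi_0'\|_2+\varepsilon(a_1+\delta),\qquad a_1\le C\varepsilon D,\qquad E(\psi-\psi')\le2D+\varepsilon(a_1+\delta).$$

Substitute the first inequality into the other two, let $\delta\to0$, and absorb the term $C\varepsilon^2a_1$. ∎

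Taking $\psi'$ to be a spatial translate of $\psi$ gives $\|\nabla\psi(t)\|_2\le C\|\nabla\psi_0\|_2$. Hence the solution exists for $m|t|\le1$. Since the charge is conserved, we can iterate. Thus $C_c^\infty$ data with $\|\psi_0\|_2<\varepsilon$ have global solutions, and on $[-\tau,\tau]$,

$$E(\psi-\psi')\le C^{1+m\tau}\|\psi_0-\psi_0'\|_2 .\tag{5.1}$$

### 5.3 Large charge

**Proposition 5.2.** *In case (L), data in $C_c^\infty\cap\mathcal D$ have solutions on $[-r,r]$, and on this interval*

$$E(\psi-\psi')\le C_M\|\psi_0-\psi_0'\|_2 .\tag{5.2}$$

*Proof.* Rescale to $r=1$. It suffices to prove (5.2) on any interval $[-\tau,\tau]$, $\tau\le1$, on which both solutions exist. Comparison with translates then bounds the $H^1$ norm and gives existence on $[-1,1]$.

**Localization.** Fix $y\in\mathbb Z^2$. Take $\zeta_y\in C_c^\infty(U(y,10))$ with $0\le\zeta_y\le1$ and $\zeta_y=1$ on $U(y,8)$.

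The field $a^C[\psi_0]-a^C[\zeta_y\psi_0]$ is curl free on $U(y,8)$. Take its primitive vanishing at $y$, and multiply it by a fixed cutoff supported in $U(y,7)$ and equal to 1 on $U(y,6)$. Call the result $\vartheta_y$. The source of this field lies outside $U(y,8)$, so the linear map $|\psi_0|^2\mapsto\vartheta_y$ is bounded from $L^1$ to $L^\infty$.

Let $(A_y,\psi_y)$ be the global Coulomb solution with the small data $e^{-i\vartheta_y}\zeta_y\psi_0$. Put

$$\Lambda_y=\vartheta_y+\int_0^t(A_0-A_{y,0})\,dt_1 .$$

The solutions $(A,\psi)$ and $(A_y+d\Lambda_y,e^{i\Lambda_y}\psi_y)$ have the same temporal potential, and the same data on $U(y,6)$. Let $w$ and $c$ be the differences of their spinors and of their spatial potentials. On compact sets,

$$\alpha^\mu\partial_\mu w=O(|w|+|c|),\qquad\partial_tc=O(|w|).$$

The energy inequality on cones and Gronwall's inequality give

$$(A,\psi)=(A_y+d\Lambda_y,e^{i\Lambda_y}\psi_y)\qquad\text{for }|x-y|<6-|t| .\tag{5.3}$$

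In particular, $j(\psi)-j(\psi_y)$ vanishes over $U(y,5)$.

**Differences.** Make the same construction for $\psi'$. Put

$$\delta=\|\psi_0-\psi_0'\|_2,\qquad q_y=\|\psi_0'\|_{L^2(U(y,10))}.$$

Then $\sum_yq_y^2\lesssim M^2$ and $\|\vartheta_y-\vartheta_y'\|_\infty\lesssim M\delta$. Proposition 5.1 gives

$$E(\psi_y-\psi_y')\lesssim\|\psi_0-\psi_0'\|_{L^2(U(y,10))}+M\delta q_y .$$

Consequently, $\sum_yE(\psi_y-\psi_y')^2\le C_M\delta^2$.

For $x\in U(y,1)$, the integral defining $A_0-A_{y,0}$ involves only points at distance at least 4 from $x$. The kernel is bounded there. Hence

$$\sup_{U(y,1)}|\Lambda_y-\Lambda_y'|(t)\le C_M\Big(\delta+\Big|\int_0^t\|\psi-\psi'\|_2\,dt_1\Big|\Big).\tag{5.4}$$

Over $U(y,1)$ we have

$$\psi-\psi'=e^{i\Lambda_y}(\psi_y-\psi_y')+(e^{i\Lambda_y}-e^{i\Lambda_y'})\psi_y',\qquad E(\psi_y')\le q_y .\tag{5.5}$$

These discs cover the plane. Square summing (5.5) at fixed time, and using (5.4) and Gronwall's inequality, gives $\sup_t\|\psi-\psi'\|_2\le C_M\delta$.

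The right side of (5.4) is therefore at most $C_M\delta$. Square summing (5.5) on an arbitrary slice now proves (5.2). ∎

### 5.4 Proof of Theorem 1

The $L^2$ statements follow from (5.1), (5.2) and density.

Write $\delta_zf=f(\cdot+z)-f$. The extended solution map commutes with translations. If $L$ is its Lipschitz constant, then

$$\|\delta_z\psi(t)\|_2\le L\|\delta_z\psi_0\|_2 .\tag{5.6}$$

For $0<s<1$,

$$\|f\|_{\dot H^s}^2=c_s\int\|\delta_zf\|_2^2\,d\pi_s(z),\qquad d\pi_s=|z|^{-2-2s}dz .$$

So $H^s$ regularity persists.

Suppose that $\psi_0^n\to\psi_0$ in $H^s$ and $t_n\to t$. Then $\delta_z\psi^n(t_n)\to\delta_z\psi(t)$ in $L^2$ for each $z$, and the majorants in (5.6) converge in $L^2(d\pi_s)$. Generalized dominated convergence gives $\psi^n(t_n)\to\psi(t)$ in $H^s$. Since $I$ is compact, the solution map is continuous into $C(I;H^s)$. ∎

## 6. The Lorenz gauge

For a regular 2-form $F$ define

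$$\mathcal LF(t)=\int_0^t\cos\big((t-t_1)|\nabla|\big)(KF)_0(t_1)\,dt_1 .$$

**Lemma 6.1.** *For regular spinor fields $u,v$ on $[-\tau,\tau]\times\mathbb R^2$ and $2<q<\infty$,*

$$\sup_t\|\mathcal Lj(u,v)(t)\|_q\le C_{q,\tau}E(u)E(v).$$

*Proof.* Normalize $\tau=1$ and $E(u)=E(v)=1$. We treat $t>0$; negative times are symmetric. We have

$$\cos(\rho|\nabla|)\,\partial_k\Delta^{-1}=\partial_k\Delta^{-1}+\partial_k\int_0^\rho\frac{\sin(\rho_1|\nabla|)}{|\nabla|}\,d\rho_1 .$$

The last integral has kernel $\frac1{2\pi}\operatorname{arccosh}(\rho/|y|)\,1_{|y|<\rho}$. Thus, with $\omega=y/|y|$,

$$\mathcal LF(t,x)=\int_0^t\!\!\int G(\rho,y)\,\omega^kF_{k0}(t-\rho,x-y)\,dy\,d\rho,$$

$$G(\rho,y)=\frac1{2\pi|y|}\Big(1-\frac{\rho\,1_{|y|<\rho}}{\sqrt{\rho^2-|y|^2}}\Big).$$

On $|y|>\rho$, the $L^q_y$ norm of $G$ is $C_q\rho^{2/q-1}$, which is integrable over $0<\rho<1$. Since $\|j(u,v)(t)\|_1\lesssim1$, Young's inequality bounds this part.

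On $|y|<\rho$ we have $|G|\le(\rho(\rho-|y|))^{-1/2}$. Split this region into the sets

$$R_{l,n}=\{2^{-l-1}<\rho\le2^{-l},\ \ 4^{-n-1}<1-|y|/\rho\le4^{-n}\},\qquad l,n\ge0 .$$

On $R_{l,n}$ we have $|G|\lesssim2^{l+n}$, and $|R_{l,n}|\lesssim2^{-3l}4^{-n}$. Its contribution therefore has $L^1_x$ norm $O(2^{-2l-n})$.

For an $L^\infty_x$ bound, put $\Pi=\frac12(I-\alpha\cdot\omega)$. The matrices $\alpha\cdot\omega$ and $\alpha\cdot\omega^\perp$ anticommute, so

$$|\omega^kj(u,v)_{k0}|\le|\langle u,(\alpha\cdot\omega^\perp)v\rangle|\le|\Pi u||v|+|u||\Pi v| .$$

For fixed $(t,x)$, the part of each cone $\rho-|y|=\text{const}$ inside the slab lies in a slice. The flux density of $u$ on this cone is $2|\Pi u|^2$. Foliating by these cones, and then by horizontal planes, gives

$$\iint_{R_{l,n}}|\Pi u|^2\le2^{-l}4^{-n},\qquad\iint_{R_{l,n}}|u|^2\le2^{-l},$$

and the same bounds hold for $v$. By Cauchy–Schwarz, the contribution of $R_{l,n}$ has $L^\infty_x$ norm $O(1)$.

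Its $L^q_x$ norm is thus $O(2^{-(2l+n)/q})$, which is summable. ∎

### Proof of Theorem 2

**The gauge transformation.** Let $\chi_0$ be the primitive of $b$ with mean zero on the unit disc. Let $(A^C,\psi^C)$ be the Coulomb solution with data $\psi_0^C=e^{-i\chi_0}\psi_0\in\mathcal D$. Define

$$\chi_1=\chi_0+\frac{1-\cos t|\nabla|}{|\nabla|^2}\operatorname{div}b+\frac{\sin t|\nabla|}{|\nabla|}a_0,\qquad\chi_2=\mathcal Lj(\psi^C),\qquad\chi=\chi_1+\chi_2 .$$

For smooth data,

$$(\partial_t^2-\Delta)\chi=-\partial_tA_0^C,\qquad\chi(0)=\chi_0,\qquad\partial_t\chi(0)=a_0-A_0^C(0).$$

Hence

$$(A,\psi)=(A^C+d\chi,\ e^{i\chi}\psi^C)\tag{6.1}$$

is a Lorenz solution with the required data.

Conversely, any smooth solution with these data has a regular spinor. By Lemma 2.1 it is gauge equivalent to $(A^C,\psi^C)$, and the gauge function solves the wave equation above. This proves uniqueness.

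It remains to show that (6.1) extends continuously to rough data.

**A class of phases.** Let $Y^0$ be the space of real functions in $L^1_{\rm loc}$. For $0<s<1$, let $Y^s$ be the subspace on which

$$|\chi|_s^2=\int\|\delta_z\chi\|_{2/s}^2\,d\pi_s(z)$$

is finite. We give it the topology defined by $L^1_{\rm loc}$ convergence and this seminorm.

The map $(\chi,f)\mapsto e^{i\chi}f$ is continuous from $Y^s\times H^s$ to $H^s$. For $s=0$ this follows from local convergence in measure. For $s>0$, use also

$$\|\delta_z(e^{i\chi}f)\|_2\le\|\delta_zf\|_2+\|\delta_z\chi\|_{2/s}\|f\|_{2/(1-s)},$$

the embedding $H^s\subset L^{2/(1-s)}$, and generalized dominated convergence.

**Continuity of the spinor.** The embedding $\dot H^1(\mathbb R^2)\subset\dot B^s_{2/s,2}$ gives $|\chi|_s\lesssim\|\nabla\chi\|_2$. With Poincaré's inequality, it shows that $\chi_0\in Y^s$ and $\chi_1\in C(I;Y^s)$ depend continuously on $(a_0,b)$. By Theorem 1, $\psi^C\in C(I;H^s)$ depends continuously on the data.

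Next, $j(u)-j(v)=j(u-v,u+v)$. Lemma 6.1, (5.1) and (5.2) therefore show that $\psi_0^C\mapsto\chi_2$ extends to a Lipschitz map $\mathcal D\to C(I;L^q)$ for every $2<q<\infty$. This map commutes with translations, so for $s>0$,

$$\|\delta_z\chi_2(t)\|_{2/s}\lesssim\|\delta_z\psi_0^C\|_2 .$$

As in Section 5.4, $\chi_2\in C(I;Y^s)$ depends continuously on $\psi_0^C\in H^s$. It follows that $\psi=e^{i\chi}\psi^C\in C(I;H^s)$ depends continuously on the data.

**Continuity of the potential.** Each of

$$A^C\in C(I;L^1+L^\infty),\qquad d\chi_1\in C(I;L^2),\qquad\nabla\chi_2\in C(I;W^{-1,4})$$

depends continuously on the data. Finally,

$$\partial_t\chi_2=-A_0^C+\int_0^t|\nabla|\sin\big((t-t_1)|\nabla|\big)A_0^C(t_1)\,dt_1 .$$

The integrand is a bounded Fourier multiplier applied to $j(\psi^C)\in C(I;L^1)\subset C(I;H^{-2})$. Thus $A\in C(I;H^{-2}_{\rm loc})$ depends continuously on the data.

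Smooth data are dense, so the extension is unique. ∎

## 7. Proof of Proposition 3

Charge conservation, the equation $dA=-j(\psi)$ and the gauge condition pass directly to the limit. It remains to treat the Dirac equation.

First consider a Coulomb solution of small charge. After a time translation, we may work on a closed ball $\Omega$ inside a slab to which Proposition 5.1 applies. Choose smooth approximations with

$$\sum_n\|\psi^{n+1}(0)-\psi^n(0)\|_2<\infty .$$

Applying Proposition 5.1 to consecutive approximations, we can write $A^n=B^n+d\chi^n$ with

$$\sum_n\Big(\|B^{n+1}-B^n\|_\Omega+\sup_\Omega|\chi^{n+1}-\chi^n|\Big)<\infty .$$

The spinors $\phi^n=e^{-i\chi^n}\psi^n$ then satisfy $\sum_nE\big(1_\Omega(\phi^{n+1}-\phi^n)\big)<\infty$.

Let $\zeta$ be a cutoff supported in $\Omega$. Apply Lemma 2.4 with $u$ equal to $1_\Omega$ times a constant spinor. This gives

$$\|\zeta\alpha(B)v\|_{L^1}\le C_{\Omega,\zeta}\|B\|_\Omega\,E(1_\Omega v).$$

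Taking $v$ constant as well gives $\|\zeta B\|_{L^1}\le C_{\Omega,\zeta}\|B\|_\Omega$.

Hence $B^n$ and $\alpha(B^n)\phi^n$ converge in $L^1_{\rm loc}$ in the interior of $\Omega$. Let $B$, $\phi$ and $\chi$ be the limits of $B^n$, $\phi^n$ and $\chi^n$. Almost everywhere convergence along a subsequence identifies the limit of the products as $\alpha(B)\phi$. So the Dirac equation passes to the limit.

By (5.3) and (5.4), a Coulomb solution of large charge is locally a gauge transform of one of small charge, with uniformly convergent gauge functions. By (6.1), a Lorenz solution is a gauge transform of a Coulomb solution, with gauge functions converging in $L^1_{\rm loc}$. Composing these transformations proves the general case. ∎
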